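\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ass}[thm]{Assertion}

\title[Short closed geodesics]{The length of a shortest closed geodesic
for curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed Riemannian $n$-manifold with sectional curvature at
least $-k^2$ and diameter $D$ has a closed geodesic of length at most
$e^{c(n)(1+kD)}D$. Thus the problem of bounding the length of a shortest
closed geodesic by the diameter has a positive answer for nonnegative
curvature. The earlier estimates under such a curvature bound depend on a
lower bound for the volume. We remove it by means of a hinge comparison for
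non-minimizing geodesics and a way of moving all loops to a bounded number
of base points.
\end{abstract}

\maketitle

\section{Introduction}

Every closed Riemannian $n$-manifold $M$ carries a closed geodesic. Here and
below closed geodesics are nonconstant. Let $\ell(M)$ be the length of a
shortest one. Gromov \cite{G3} asked whether $\ell(M)$ is bounded in terms of
$n$ and the volume. The companion problem asks whether $\ell(M)\le C(n)D$,
where $D$ is the diameter. The history of both problems can be found in
\cite{CK}. In this paper we solve the second one for manifolds of nonnegative
curvature, and we obtain an estimate for every lower curvature bound.

If $M$ is not simply connected, then $\ell(M)\le 2D$. For the 2-sphere a bound
by $D$ is due to Croke \cite{C}. In higher dimensions the known estimates
involve further quantities. Nabutovsky and Rotman \cite{NR1}, extending
\cite{R1}, bounded $\ell(M)$ in terms of a lower bound for the sectional
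curvature, an upper bound for $D$ and a positive lower bound for the volume.
The estimate of Wu and Zhu \cite{WZ} for 4-manifolds with bounded Ricci
curvature also depends on the volume, as do the estimates of \cite{BCRS} for
families of curves. Rotman \cite{R2} proved that $\ell(M)\le 8\pi n$ if
${\rm Ric}\ge n-1$. That bound deteriorates as the lower curvature bound tends
to zero. As far as we know, no bound by $n$ and $D$ alone was available even
for nonnegative sectional curvature.

The main difficulty is that a short loop may be contractible through loops
with a fixed base point only by becoming very long. A lower volume bound
excludes this, since balls of a definite size are then contractible in
slightly larger balls. On a collapsed manifold there is no such size.
Moreover, the geodesic loops which cause the trouble run past the cut locus
of their base point, so the usual Toponogov theorem does not apply to them.

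We write $K_M$ for the sectional curvature and $|\gamma|$ for the length of a
curve $\gamma$. The symbol $c(n)$ denotes positive constants depending only on
$n\ge2$.

\begin{thm}[The length estimate]\label{main1}
Let $M$ be a closed Riemannian $n$-manifold with diameter $D$ and
$K_M\ge -k^2$, $k\ge0$. Then
\[
\ell(M)\le e^{c(n)(1+kD)}D.
\]
\end{thm}

\begin{thm}[The contraction of loops]\label{main2}
Let $M$ be as in Theorem \ref{main1}. Assume that $M$ has no closed geodesic of
Morse index zero and length at most $3D$. Then every loop $\gamma$ can be
contracted, with its base point fixed, through loops of length at most
$|\gamma|+e^{c(n)(1+kD)}D$.
\end{thm}

For $k=0$ the estimates are invariant under scaling.

\begin{cor}\label{cor1}
Every closed $n$-manifold of nonnegative sectional curvature and diameter $D$
has a closed geodesic of length at most $c(n)D$.
\end{cor}

\begin{cor}\label{cor2}
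Let $M$ be a closed orientable manifold of even dimension $n$, positive
sectional curvature and diameter $D$. Then every loop $\gamma$ can be
contracted, with its base point fixed, through loops of length at most
$|\gamma|+c(n)D$. For $o,p\in M$ and $m\ge1$, every map of the $m$-sphere into
the space of paths from $o$ to $p$ is homotopic to a map into the paths of
length at most $c(n)m^2D$.
\end{cor}

One step of our proof resembles the work of Innami, Shiohama and Uneme \cite{ISU} on
the Alexandrov-Toponogov theorem for radial curvature. They compare a side of
a triangle with a model surface through the distance to one vertex $o$, using
only the curvature along geodesics from $o$. They control the passage through
cut points by working in the solid ellipsoids $d(o,x)+d(x,p)\le H$. Such an ellipsoid is the union
of the curves of length at most $H$ from $o$ to $p$. We keep only one
component of that space of curves, and we measure the distance to $o$ inside
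the component. This gives a hinge comparison which is valid beyond the cut
locus and which remembers the homotopy (Lemma \ref{hinge}).

The proof of the theorems runs as follows. The {\em height} of a loop is the
least length needed to contract it with a fixed base point. Suppose that a
short loop has a very large height and that there is no short closed geodesic
of index zero. Shrinking loops freely, we find loops of many different
heights, where the lower ones are essentially the shorter ones (Assertion
\ref{A1}). We move a definite fraction of them to a common base point, changing
their lengths by a bounded factor (Proposition \ref{sinks}). There we replace
them by extremal geodesic loops (Assertion \ref{A2}). The hinge comparison
allows only boundedly many of these to start in nearly the same direction
(Assertion \ref{A3}). This bounds the heights, and a min-max argument then
produces the closed geodesic.

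Several other ideas are borrowed. The height is a variant of the depth of
Nabutovsky and Rotman \cite{NR2}, and the principle that a bound on it shortens
all families of curves is theirs. Homotopy classes with a length constraint
are also the basis of \cite{N}. The counting of directions is modelled on
Gromov's short bases \cite{G1}. Proposition \ref{sinks} combines the
compression of balls in Gromov's Betti number theorem \cite{G2} with the use of
gradient flows by Kapovitch, Petrunin and Tuschmann \cite{KPT}. The barrier
argument in Lemma \ref{hinge} follows Karcher \cite{Ka}.

In \S2 we fix the notation and restate the results. In \S3 we collect the
properties of the height. The hinge comparison is proved in \S4, and the
loops are moved to common base points in \S5. Families of curves are treated
in \S6. We prove the theorems in \S7 and the corollaries in \S8. For the
standard facts of Riemannian geometry see \cite{CE}.

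\section{Notations and statements}

All manifolds are smooth and connected. After scaling the metric and putting
$\kappa=\max\{1,kD\}$, we assume in \S\S2--7 that
\begin{equation}\label{norm}
{\rm diam}\,M=1,\qquad K_M\ge-\kappa^2,\qquad \kappa\ge1 .
\end{equation}
We denote open and closed metric balls by $B(z,r)$ and $\bar B(z,r)$.

A {\em curve} is a continuous rectifiable path. Its reverse is $\bar c$, and
$cc'$ is the curve $c$ followed by $c'$. We write $c\sim_Hc'$ if $c$ and $c'$ are
homotopic, with fixed end points, through curves of length at most $H$. The
equivalence classes are called {\em $H$-classes}. Reparameterization does not
change the class. Neither does the insertion of an arc of the form
$\sigma\bar\sigma$, provided that the longer curve has length at most $H$.

The {\em height} of a loop $\gamma$, based at any point of $M$, is
\[
h(\gamma)=\inf\{H \mid \gamma\sim_H \mbox{the constant loop}\}
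\in[0,\infty].
\]
Clearly $h(\bar\gamma)=h(\gamma)\ge|\gamma|$. In a {\em free homotopy}
$\gamma_s$ of loops the base point may move. The path $s\mapsto\gamma_s(0)$ is
called its {\em track}.

The hypothesis of Theorem \ref{main2} now reads
\begin{equation}\label{hyp}
\mbox{$M$ has no closed geodesic of index zero and length at most $3$.}
\end{equation}
Both main theorems follow from the next two statements.

\begin{thm}\label{re1}
Assume \eqref{norm} and \eqref{hyp}. There is a number $S$ with
$3\le S\le e^{c(n)\kappa}$ such that $h(\gamma)<S$ for every loop $\gamma$ with
$|\gamma|\le3$.
\end{thm}

Let $\Omega_{o,p}$ be the space of continuous paths from $o$ to $p$ with the
uniform topology.

\begin{thm}\label{re2}
Assume that ${\rm diam}\,M=1$, that $S\ge3$ and that $h(\gamma)<S$ for every loop
$\gamma$ with $|\gamma|\le3$. Then the following hold.
\begin{enumerate}
\item Every curve $c$ lies in the same $(|c|+S)$-class as a curve of length at
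most $2$.
\item Every continuous map $\mathbb S^m\to\Omega_{o,p}$, $m\ge1$, is homotopic to
a map into the broken geodesics of length at most $(m+1)^2(S+1)$.
\end{enumerate}
\end{thm}

We use four known facts.

\begin{enumerate}
\item[(F1)] (Birkhoff, Lyusternik and Fet; see \cite{Kl}.) Let $m\ge1$. If a map
of $\mathbb S^m$ into the broken geodesic loops at $o$ of length at most $L$ is
not null-homotopic in $\Omega_{o,o}$, then $\ell(M)\le L$.

\item[(F2)] (Bishop and Gromov.) Put $R=1/(1000\kappa)$. Then $M$ is covered by
at most $e^{c(n)\kappa}$ closed balls of radius $R$. A closed ball of radius
$r\le R$ is covered by at most $c(n)$ closed balls of radius $r/1000$ centered in
it.

\item[(F3)] (Hessian comparison.) On the set where $f=d(y,\cdot)$ is at least
$\rho>0$, the function $f$ is $\Lambda$-concave for $\Lambda=1/\rho+\kappa$. This
means that $f(c(t))-\Lambda t^2/2$ is concave along every unit speed geodesic
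$c$ in that set.

\item[(F4)] (See \cite[\S\S1--2]{P}.) A 1-Lipschitz $\Lambda$-concave function $f$
on an open set $U$ has a gradient $\nabla f$, with $|\nabla f|\le1$ and
$df(e)\le\langle\nabla f,e\rangle$ for all tangent vectors $e$. It has a
continuous forward gradient flow $\Phi_s$, whose trajectories have right
derivative $\nabla f$. While a curve $c$ stays in a compact subset of $U$ under
the flow, we have $|\Phi_s\circ c|\le e^{\Lambda s}|c|$.
\end{enumerate}

\section{Heights of loops}

\begin{lem}\label{compact}
\begin{enumerate}
\item Fix two end points and numbers $H'<H$. The curves of length at most $H'$
meet only finitely many $H$-classes. Each of these classes contains a shortest
curve, and that curve is a geodesic, possibly constant.
\item Assume \eqref{hyp}. Then every loop $\gamma$ with $0<|\gamma|\le3$ is freely
homotopic to a constant loop through loops of length at most $2|\gamma|$.
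\end{enumerate}
\end{lem}

\begin{proof}
Parameterize the curves of length at most $H'$ as $H'$-Lipschitz maps on
$[0,1]$. These maps form a compact set in the uniform topology, and the length
is lower semicontinuous on it. Let $c$ and $c'$ be two of them at uniform
distance at most $\eta$, where $\eta$ is less than the injectivity radius. Let
$\lambda_t$ be the minimizing segment from $c(t)$ to $c'(t)$. The curves
\begin{equation}\label{cross}
c|_{[0,t]}\;\lambda_t\;c'|_{[t,1]}\;\bar\lambda_1,\qquad 0\le t\le1,
\end{equation}
have length at most $H'+2\eta$. If the end points of $c$ and $c'$ agree, this
shows that $c\sim_Hc'$ when $H'+2\eta\le H$. So the $H$-class is locally constant
on our compact set. Hence there are finitely many classes, and each has a
shortest member. That member has length less than $H$, so it cannot be
shortened locally. It is therefore a geodesic.

For (2) take $H'=|\gamma|$ and $H=2|\gamma|$. If $c$ and $c'$ are loops, the
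curves \eqref{cross} give a free homotopy between them, after the arcs
$\lambda_0=\lambda_1$ have been retracted. As before, there is a shortest loop
among those freely homotopic to $\gamma$ through loops of length at most $H$.
It is constant or a closed geodesic of index zero. By \eqref{hyp} it is
constant.
\end{proof}

We put $h_H(\gamma)=\max\{h(\gamma),H\}$.

\begin{lem}\label{height}
\begin{enumerate}
\item If $\gamma\sim_H\gamma'$ and $h(\gamma)>H$, then $h(\gamma')=h(\gamma)$.
\item If the loops $\alpha$ and $\beta$ have the same base point and
$h(\alpha)<h(\beta)<\infty$, then $|h(\bar\beta\alpha)-h(\beta)|\le|\alpha|$.
\item Let $\gamma_s$, $0\le s\le1$, be a free homotopy through loops of length at
most $H$, one of which has finite height. Then $h_H(\gamma_s)$ is finite and
continuous in $s$. If the track has length at most $W$, then
$|h_H(\gamma_0)-h_H(\gamma_1)|\le2W$.
\end{enumerate}
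\end{lem}

\begin{proof}
If $\gamma\sim_H\gamma'$, then $h_H(\gamma)=h_H(\gamma')$. This proves (1).

Contracting first $\bar\beta$ and then $\alpha$, we get
\[
h(\bar\beta\alpha)\le\max\{h(\beta)+|\alpha|,\,h(\alpha)\}=h(\beta)+|\alpha|.
\]
Conversely, deform $\bar\beta$ to $\bar\beta\alpha\bar\alpha$. This uses loops of
length at most $|\beta|+2|\alpha|\le h(\bar\beta\alpha)+|\alpha|$. Then contract
$\bar\beta\alpha$, and finally $\bar\alpha$. We obtain
\[
h(\beta)\le\max\{h(\bar\beta\alpha)+|\alpha|,\,h(\alpha)\}.
\]
Since $h(\alpha)<h(\beta)$, this proves (2).

For (3), let $\tau_s$ be a continuous family of curves of length at most $W$
from $\gamma_0(0)$ to $\gamma_s(0)$, with $\tau_0$ constant. The loops
$\tau_s\gamma_s\bar\tau_s$ show that
$\gamma_0\sim_{H+2W}\tau_1\gamma_1\bar\tau_1$. The last loop has height at most
$h(\gamma_1)+2W$. Hence
\[
h_H(\gamma_0)\le h_H(\gamma_1)+2W .
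\]
Taking for $\tau_s$ the initial arcs of the track, and then reversing the
homotopy, we get the last claim. On a short parameter interval the track has
small diameter, and we may take minimizing segments for the $\tau_s$. Then $W$
is small, which gives the finiteness and the continuity.
\end{proof}

\section{Ellipsoids and hinges}

The geodesics in the next lemma need not be minimizing. We apply it to
geodesic loops.

\begin{lem}\label{hinge}
Let $\alpha:[0,a]\to M$ and $\beta:[0,b]\to M$, $a,b>0$, be unit speed geodesics
which start from the same point with angle $\theta$. Let $H>b+3a$, and assume
that $\beta$ is shortest in its $(H+a)$-class. Then there is a curve
$\sigma\sim_H\bar\beta\alpha$ with
\[
\cosh\kappa|\sigma|\le\cosh\kappa a\cosh\kappa b
-\sinh\kappa a\sinh\kappa b\cos\theta .
\]
\end{lem}

\begin{proof}
Put $o=\beta(b)$ and $p=\alpha(a)$. For $0\le t\le a$ let $\mathcal E_t$ be the set
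of curves $\sigma$ from $o$ to $\alpha(t)$ such that
\[
\sigma\,\alpha|_{[t,a]}\sim_H\bar\beta\alpha .
\]
These sets play the part of the ellipsoid with foci $o$ and $p$. The set
$\mathcal E_t$ is a union of $(H-a+t)$-classes, and it contains
$\bar\beta\,\alpha|_{[0,t]}$. By Lemma \ref{compact} (1) it has a shortest member,
which is a geodesic. Let $r(t)\le b+t$ be its length.

The function $r$ is 1-Lipschitz. Indeed, extend a shortest member of
$\mathcal E_t$ along $\alpha$ up to $\alpha(t')$. The result belongs to
$\mathcal E_{t'}$. This is obvious if $t'>t$. If $t'<t$, we only insert an arc
run back and forth, and the total length is at most $b+3a<H$.

Next, $r(0)=b$. Indeed, if $\sigma\in\mathcal E_0$, then
\[
\sigma\sim_{H+a}\sigma\alpha\bar\alpha\sim_{H+a}\bar\beta\alpha\bar\alpha
\sim_{H+a}\bar\beta ,
\]
and so $|\sigma|\ge b$ by our assumption.

Put $\varphi(t)=\cosh\kappa r(t)$. We claim that at every $t\in[0,a)$ there is a
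smooth function $\varphi_t(s)$, defined for small $s$, such that
\begin{equation}\label{barrier}
\varphi_t(0)=\varphi(t),\qquad \varphi_t(s)\ge\varphi(t+s),\qquad
\varphi_t''(0)\le\kappa^2\varphi(t).
\end{equation}
Here $s\ge0$ in the inequality $\varphi_t(s)\ge\varphi(t+s)$ if $t=0$. If
$r(t)=0$, take $\varphi_t(s)=\cosh\kappa s$. Suppose that $r=r(t)>0$. Let
$\sigma:[0,r]\to M$ be a shortest member of $\mathcal E_t$, where we take
$\sigma=\bar\beta$ if $t=0$. Let $E=E^\top+E^\perp$ be the parallel field along
$\sigma$ with $E(r)=\alpha'(t)$, split into its tangential and normal parts. Put
\[
\sigma_s(u)=\exp_{\sigma(u)}s\Big(\frac ur\,E^\top(u)
+\frac{\sinh\kappa u}{\sinh\kappa r}\,E^\perp(u)\Big).
\]
This curve joins $o$ to $\alpha(t+s)$. Since $r+a-t<H$, it belongs to
$\mathcal E_{t+s}$ for small $s$. Its length $l(s)$ satisfies, by the variation
formulas and the curvature bound along $\sigma$,
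\[
l'(0)=\langle\sigma'(r),\alpha'(t)\rangle,\qquad
l''(0)\le\kappa\coth(\kappa r)\,\big(1-l'(0)^2\big).
\]
So $\varphi_t(s)=\cosh\kappa l(s)$ satisfies \eqref{barrier}. For $t=0$ we have
$l'(0)=-\cos\theta$.

The corresponding function in the hyperbolic plane of curvature $-\kappa^2$ is
\[
\tilde\varphi(t)=\cosh\kappa t\cosh\kappa b-\sinh\kappa t\sinh\kappa b\cos\theta .
\]
It satisfies $\tilde\varphi''=\kappa^2\tilde\varphi$, $\tilde\varphi(0)=\varphi_0(0)$
and $\tilde\varphi'(0)=\varphi_0'(0)$. Suppose that $\varphi(a)>\tilde\varphi(a)$.
Choose $\varepsilon>0$ so that
\[
\chi(t)=\varphi(t)-\tilde\varphi(t)-\varepsilon\sinh\kappa t
\]
vanishes at $t=a$. We have $\chi(0)=0$ and $\chi(t)<0$ for small $t>0$. Hence
$\chi$ has a negative minimum at an interior point $t$. By \eqref{barrier}, the
function $\varphi_t(s)-\tilde\varphi(t+s)-\varepsilon\sinh\kappa(t+s)$ has a local
minimum at $s=0$, while its second derivative there is at most
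$\kappa^2\chi(t)<0$. This is impossible. Thus $\varphi(a)\le\tilde\varphi(a)$, and
a shortest member of $\mathcal E_a$ is the required curve.
\end{proof}

\begin{cor}\label{short}
In Lemma \ref{hinge} assume moreover that $a,b\le B$, $a\le 5b/4$ and
$\theta\le e^{-\kappa B}/4$. Then $|\sigma|\le b-a/2$.
\end{cor}

\begin{proof}
Since $\sinh x\le xe^x$ and $1-\cos\theta\le\theta^2/2$, we have
\begin{align*}
\cosh\kappa|\sigma|
&\le\cosh\kappa(b-a)+(1-\cos\theta)\sinh\kappa a\sinh\kappa b\\
&\le\cosh\kappa(b-a)+\kappa^2ab/32 .
\end{align*}
Since $b-3a/4\ge b/16$, we also have
\begin{align*}
\cosh\kappa(b-a/2)-\cosh\kappa(b-a)
&=2\sinh\kappa(b-3a/4)\,\sinh(\kappa a/4)\\
&\ge\kappa^2ab/32 .
\end{align*}
As $b-a/2>0$, the claim follows.
\end{proof}

\section{Moving loops to common base points}

A loop can be dragged to any base point, but this may add an amount
comparable to the diameter to its length. We need the length to change by a
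bounded factor, however short the loop is. The assumption \eqref{hyp} is not
used in this section.

\begin{prop}\label{sinks}
There are a constant $A=A(n)\ge1$ and a set $Z\subset M$ of at most
$e^{c(n)\kappa}$ points with the following property. Every nonconstant loop
$\gamma$ is freely homotopic to a loop based at a point of $Z$, through loops of
length at most $A|\gamma|$ and with a track of length at most $1$.
\end{prop}

A {\em marked ball} is a triple $(z,r,Y)$, where $z\in M$, $0<r\le R$ with $R$ as
in (F2), and $Y\subset M$ is a finite set such that
\begin{enumerate}
\item[(M1)] $d(z,y)\ge500r$ for all $y\in Y$;
\item[(M2)] for every $x\in\bar B(z,2r)$, any two minimizing segments from $x$ to
distinct points of $Y$ make an angle of at least $\pi/4$.
\end{enumerate}
By (M2), $Y$ has at most $k_0=k_0(n)$ points. By (M1) and (F3), each function
$d(y,\cdot)$, $y\in Y$, is $\Lambda$-concave on $B(z,10r)$ with
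\begin{equation}\label{lambda}
\Lambda=\frac1{300r}\ge\frac1{490r}+\kappa .
\end{equation}

Fix a marked ball. We say that a point $x$ is {\em covered as seen from $w$} if
\begin{equation}\label{covered}
d(y,w)-d(y,x)\ge\tfrac12d(x,w)\quad\mbox{for some } y\in Y .
\end{equation}
Put $r_i=2^{-i}r$ and $z_0=z$. Suppose that $z_i$ has been defined. If there is
a point $w\in\bar B(z_i,r_i)$ such that every $x$ with
$r_i/2\le d(x,w)\le2r_i$ is covered as seen from $w$, we choose one and put
$z_{i+1}=w$. Otherwise the sequence stops. Let $z^*$ be its last term if it
stops, and its limit if it does not. We call $z^*$ the {\em end} of the marked
ball. Since $d(z_i,z_{i+1})\le r_i$, we have
\begin{equation}\label{chain}
d(z,z_i)\le2r-2r_i,\qquad d(z_i,z^*)\le2r_i .
\end{equation}

Suppose that the sequence stops at $z_I$. By (F2) we cover $\bar B(z_I,r_I)$ by
at most $c(n)$ balls $\bar B(w,r')$ with $w\in\bar B(z_I,r_I)$ and $r'=r_I/1000$.
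For each of these $w$ there is a point $x_w$, with
$r_I/2\le d(x_w,w)\le2r_I$, which is not covered as seen from $w$. We call the
triples $(w,r',Y\cup\{x_w\})$ the {\em successors} of $(z,r,Y)$.

\begin{lem}\label{successor}
Every successor is a marked ball, and $x_w\notin Y$.
\end{lem}

\begin{proof}
Put $s=d(x_w,w)$, so that $500r'\le s\le2r$. By \eqref{chain} we have
$\bar B(w,2r')\subset\bar B(z,2r)$. Hence $d(w,y)\ge498r$ for $y\in Y$. This gives
(M1) and $x_w\notin Y$. It also gives (M2) for pairs of points of $Y$.

Let $x\in\bar B(w,2r')$ and $y\in Y$, and put $t=d(x,x_w)\le3r$. We have
$d(x,w)\le s/250$. Since $x_w$ is not covered as seen from $w$,
\[
d(y,x_w)>d(y,w)-\frac s2\ge d(y,x)-\frac s2-\frac s{250}\ge d(y,x)-0.6\,t .
\]
Let $\omega$ be the angle between two minimizing segments from $x$ to $x_w$ and
to $y$. The first of them lies in $B(z,10r)$. The first variation formula and
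\eqref{lambda} give
\[
d(y,x_w)\le d(y,x)-t\cos\omega+\Lambda t^2/2\le d(y,x)-t\cos\omega+t/200 .
\]
Thus $\cos\omega\le0.605$, and $\omega\ge\pi/4$.
\end{proof}

\begin{lem}\label{push}
Suppose that $z_{i+1}$ is defined. Let $\gamma$ be a loop with $|\gamma|\le2r_i$,
based in $\bar B(z_i,r_i)$. Then $\gamma$ is freely homotopic to a loop based in
$\bar B(z_{i+1},r_{i+1})$, through loops of length at most
$e^{6\Lambda r_i}|\gamma|$ and with a track of length at most $6r_i$.
\end{lem}

\begin{proof}
Put $w=z_{i+1}$. Let $x$ be the base point and $t=d(x,w)\le2r_i$. If
$t\le r_i/2$, there is nothing to do. Otherwise choose $y$ as in
\eqref{covered}, and apply the gradient flow of $f=d(y,\cdot)$ to the loop for
the time $t/10$.

Let $x_s$ be the trajectory of $x$, and put $t_s=d(x_s,w)$. For $0\le s\le t/10$
we have
\[
f(w)-f(x_s)\ge0.4\,t,\qquad 0.9\,t\le t_s\le1.1\,t .
\]
A minimizing segment from $x_s$ to $w$ lies in $B(z,10r)$. If $e$ is its initial
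vector, then (F4) and \eqref{lambda} give
\[
\langle\nabla f,e\rangle\ge df(e)\ge\frac{f(w)-f(x_s)}{t_s}-\frac{\Lambda t_s}2
\ge\frac4{11}-\frac{2.2}{600}>\frac13 .
\]
By the first variation formula, $t_s$ decreases at a rate of at least $1/3$.

We repeat this step, with a new choice of $y$, as long as the base point is
outside $\bar B(w,r_i/2)$. Each step lasts at least $r_i/20$, and the total time
is at most $3\cdot2r_i$. So the process ends. By \eqref{chain} the original loop
lies in $\bar B(z,2r)$. Its points move with speed at most $1$, so they stay in
$\bar B(z,8r)$. The bound for the lengths now follows from (F4).
\end{proof}

\begin{proof}[Proof of Proposition \ref{sinks}]
Cover $M$ by balls $\bar B(z,R)$ as in (F2), and regard them as marked balls with
$Y=\emptyset$. Form their successors, the successors of these, and so on. By
Lemma \ref{successor} the set $Y$ gains one point each time, so there are at
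most $k_0+1$ generations. Hence we obtain at most $e^{c(n)\kappa}$ marked balls.
Let $Z$ be the set of their ends.

Let $(z,r,Y)$ be one of these marked balls, and let $\gamma$ be a loop based in
$\bar B(z,r)$ with $|\gamma|\le\delta$, where $\delta>0$. We apply Lemma
\ref{push} for $i=0,1,\dots$, as long as $r_i>\delta$ and $z_{i+1}$ is defined.
This is legitimate, because $\sum6r_i\le12r$ and $e^{12\Lambda r}<2$, so that all
the lengths stay below $2\delta$. After finitely many steps we have a loop of
length at most $2\delta$, based in some $\bar B(z_i,r_i)$. The track so far has
length at most $12r$. There are two cases.

If $r_i\le\delta$, the base point is within $3r_i\le3\delta$ of $z^*$ by
\eqref{chain}. We drag it to $z^*$ along a minimizing segment. The lengths stay
at most $8\delta$, the track gains at most $3r$, and we have arrived in $Z$.

Otherwise the sequence stops at $z_i$. The base point then lies in the ball of
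a successor. We start again there, with $2\delta$ in place of $\delta$.

We begin in a ball of the first generation with $\delta=|\gamma|$. The second
case occurs at most $k_0$ times. So all the lengths are at most
$8\cdot2^{k_0}|\gamma|$. The whole track has length at most
$15R\sum_{j\ge0}1000^{-j}<1$. We put $A=8\cdot2^{k_0}$.
\end{proof}

\section{Families of curves}

We now prove Theorem \ref{re2}, which involves no curvature. Statements of this
kind, with a better dependence on $m$, are due to Nabutovsky and Rotman
\cite{NR2}. We include a short proof of the form that we need.

\begin{proof}[Proof of Theorem \ref{re2}]
Suppose that $|c|>2$. Let $c_1$ be the initial arc of length $2$, and let $\tau$
be a minimizing segment with the same end points. The loop $c_1\bar\tau$ has
length at most $3$. Hence
\[
c_1\sim_{S+1}c_1\bar\tau\tau\sim_{S+1}\tau .
\]
Replacing $c_1$ by $\tau$ shortens $c$ by at least $1$, through curves of length
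less than $|c|+S$. Repeating this, we get (1).

For (2), let $F:\mathbb S^m\to\Omega_{o,p}$ be continuous. Replace the arcs of a
fine partition of $[0,1]$ by minimizing segments, and reparameterize with
constant speed. This changes $F$ by a homotopy and does not increase lengths.
So we may assume that all the $F(u)$ are broken geodesics of constant speed at
most some number $L$. We shall deform $F$ so that all lengths become at most
\begin{equation}\label{iterate}
L'=\frac m{m+1}L+m(S+1)+3 .
\end{equation}
The iterates of $L\mapsto L'$ converge to $(m+1)(m(S+1)+3)$, which is less than
$(m+1)^2(S+1)$. So this will prove (2).

Divide $[0,1]$ into equal intervals $I_0,\dots,I_m$. Fix $\eta\le1/2$ less than the
injectivity radius. Take the barycentric subdivision of a triangulation of
$\mathbb S^m$. We choose it so fine that $F(u)$ and $F(v)$ are at uniform distance
at most $\eta$ whenever $u$ lies in the star of the vertex $v$. Give $v$ the color
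$i$ if it is the barycenter of an $i$-simplex. The open stars of distinct
vertices of the same color are disjoint.

Let $v$ have color $i$, and let $u$ lie in its star. We define a homotopy
$G_v(u,s)$, $0\le s\le1$, of the arc $F(u)|_{I_i}$ with fixed end points. First we
use the curves \eqref{cross} on the interval $I_i$. They deform the arc into
$F(v)|_{I_i}$ with two segments of length at most $\eta$ attached. Then we shorten
$F(v)|_{I_i}$ by a homotopy given by (1), the same one for all $u$. The result is
continuous in $(u,s)$. All the curves $G_v(u,s)$ have length at most
$L/(m+1)+S+1$, and $G_v(u,1)$ has length at most $3$.

Let $\xi_v$ be the barycentric coordinate of $v$, and put
$\phi_v=\min\{1,(m+1)\xi_v\}$. On the open star of each vertex $v$, of color $i$,
we run $G_v$ on the arc $F(u)|_{I_i}$ up to the time $\phi_v(u)$. These
deformations do not interfere, and together they define a homotopy of $F$. For
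every $u$ some $\phi_v(u)$ equals $1$. So one of the $m+1$ resulting arcs has
length at most $3$, and each of the others has length at most $L/(m+1)+S+1$.
This gives \eqref{iterate}.
\end{proof}

\section{Proof of Theorems}

\begin{proof}[Proof of Theorem \ref{re1}]
Let $A$ and $Z$ be as in Proposition \ref{sinks}. Put
\[
B=6A,\qquad H_j=10jB\quad(j=1,2,\dots).
\]
Suppose that some loop of length at most $3$ has height at least $H_J$. We shall
show that $J\le e^{c(n)\kappa}$.

For $1\le j\le J$ put
\[
\mu_j=\inf\{\,|\gamma| \mid h(\gamma)\ge H_j\},
\]
where $\gamma$ ranges over the loops at all points of $M$. Then $\mu_j\le3$. A loop
shorter than the injectivity radius is contracted by replacing its initial arcs
by minimizing segments, so its height equals its length. Hence $\mu_j>0$.

\begin{ass}\label{A1}
For each $j\le J$ there is a loop $\gamma_j$, based at a point of $Z$, such that
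\[
|h(\gamma_j)-H_j|\le2,\qquad |\gamma_j|\le B,\qquad |\gamma_j|\le4A\mu_j .
\]
\end{ass}

\begin{proof}
Choose a loop of height at least $H_j$ and length at most $\min\{3,2\mu_j\}$. By
Lemma \ref{compact} (2) it is freely homotopic to a constant through loops of
length at most $\min\{6,4\mu_j\}$. The assumption \eqref{hyp} is needed only
here. By Lemma \ref{height} (3), the function $h_6$ passes continuously from a
value at least $H_j$ to the value $6$. So one of these loops has height exactly
$H_j$. We apply Proposition \ref{sinks} to it and call the result $\gamma_j$. Lemma
\ref{height} (3), with $H=B$ and $W=1$, gives $|h_B(\gamma_j)-H_j|\le2$. Since
$H_j-2>B$, we have $h_B(\gamma_j)=h(\gamma_j)$.
\end{proof}

Let $\mathcal A_j$ be the set of loops $\beta$, with the same base point as
$\gamma_j$, such that
\begin{equation}\label{Aj}
|h(\beta)-h(\gamma_j)|\le2\,(|\gamma_j|-|\beta|).
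\end{equation}
Thus a member of $\mathcal A_j$ may differ from $\gamma_j$ in height only in
proportion to the length it saves. The set contains $\gamma_j$. Every
$\beta\in\mathcal A_j$ satisfies
\begin{equation}\label{window}
|\beta|\le|\gamma_j|\le B,\qquad |h(\beta)-H_j|\le2B+2\le3B .
\end{equation}

\begin{ass}\label{A2}
The set $\mathcal A_j$ has a shortest member $\beta_j$. It is a nonconstant
geodesic loop and is shortest in its $6B$-class. Moreover,
\begin{equation}\label{mono}
|\beta_i|\le4A\,|\beta_j|\qquad\mbox{for } i<j .
\end{equation}
\end{ass}

\begin{proof}
By \eqref{window}, the members of $\mathcal A_j$ have height at least $7B$. By
Lemma \ref{height} (1), the height is constant on their $6B$-classes. So a
shortest loop in such a class again satisfies \eqref{Aj}. By Lemma
\ref{compact} (1) there are only finitely many of these classes, and the first
two claims follow.

If $i<j$, then $h(\beta_j)\ge H_j-3B>H_i$. Hence $|\beta_j|\ge\mu_i$. On the other
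hand, $|\beta_i|\le|\gamma_i|\le4A\mu_i$. This proves \eqref{mono}.
\end{proof}

\begin{ass}\label{A3}
Let $i<j$. Suppose that $\beta_i$ and $\beta_j$ have the same base point and that
their initial vectors make an angle of at most $\theta_0=e^{-\kappa B}/4$. Then
$|\beta_i|>\frac54|\beta_j|$.
\end{ass}

\begin{proof}
Put $a=|\beta_i|$ and $b=|\beta_j|$, and suppose that $a\le5b/4$. We apply Lemma
\ref{hinge} and Corollary \ref{short} to $\alpha=\beta_i$ and $\beta=\beta_j$ with
$H=5B$. This is allowed, since $b+3a<5B$ and $H+a\le6B$. We obtain a loop $\sigma$
with
\[
\sigma\sim_{5B}\bar\beta_j\beta_i,\qquad |\sigma|\le b-a/2 .
\]
By \eqref{window} we have $h(\beta_i)<h(\beta_j)$. So Lemma \ref{height} (2) gives
\[
|h(\bar\beta_j\beta_i)-h(\beta_j)|\le a .
\]
In particular $h(\bar\beta_j\beta_i)\ge H_j-4B>5B$. Hence
$h(\sigma)=h(\bar\beta_j\beta_i)$ by Lemma \ref{height} (1). It follows that
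\[
|h(\sigma)-h(\gamma_j)|\le a+2(|\gamma_j|-b)\le2(|\gamma_j|-|\sigma|).
\]
Thus $\sigma$ belongs to $\mathcal A_j$ and is shorter than $\beta_j$. This is a
contradiction.
\end{proof}

We can now count. Divide the unit tangent sphere at each point of $Z$ into at
most $c(n)\theta_0^{1-n}$ sets of angular diameter at most $\theta_0$. Suppose
that the initial vectors of $\beta_{j_1},\dots,\beta_{j_q}$, where
$j_1<\dots<j_q$, lie in one of these sets. By Assertion \ref{A3} and
\eqref{mono},
\[
(5/4)^{q-1}|\beta_{j_q}|\le|\beta_{j_1}|\le4A\,|\beta_{j_q}| .
\]
Hence $q\le1+\log_{5/4}(4A)$. Since $A$ and $B$ depend only on $n$, and
$\kappa\ge1$, we conclude that
\[
J\le \#Z\cdot c(n)\theta_0^{1-n}\cdot\big(1+\log_{5/4}(4A)\big)
\le e^{c(n)\kappa}.
\]
So the theorem holds with $S=H_{J_0}$, where $J_0$ is the least integer
exceeding this bound.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
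Normalize the metric as in \eqref{norm}, and recall that $\kappa\le1+kD$. If
\eqref{hyp} fails, then $\ell(M)\le3$ and there is nothing more to prove. So we
assume \eqref{hyp}, and we let $S$ be given by Theorem \ref{re1}.

By Theorem \ref{re2} (1), a loop $\gamma$ is deformed to a loop of length at most
$2$ through loops of length at most $|\gamma|+S$. The latter loop has height less
than $S$. This proves Theorem \ref{main2}.

In particular $M$ is simply connected. Since $H_n(M;\mathbb Z)\ne0$, the Hurewicz
theorem gives an $m$ with $1\le m\le n-1$ and
$\pi_m(\Omega_{o,o})=\pi_{m+1}(M)\ne0$. By Theorem \ref{re2} (2), a nontrivial
element is represented by broken geodesic loops of length at most $n^2(S+1)$.
By (F1),
\[
\ell(M)\le n^2(S+1)\le e^{c(n)\kappa}.
\]
Scaling back, we obtain Theorem \ref{main1}.
\end{proof}

\section{Nonnegative and positive curvature}

Corollary \ref{cor1} is the case $k=0$ of Theorem \ref{main1}.

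\begin{proof}[Proof of Corollary \ref{cor2}]
We use Synge's argument. Since $M$ is orientable and of even dimension, every
closed geodesic has a closed parallel unit normal field. The second variation
of the length in this direction is negative. So no closed geodesic has index
zero. Scale the metric so that $D=1$. Then \eqref{norm} holds with $\kappa=1$,
and \eqref{hyp} holds. The two claims follow from Theorems \ref{main2},
\ref{re1} and \ref{re2} (2).
\end{proof}

\begin{rem}{\rm
The constants can be computed from the proof, but they are large. Already $A$
is exponential in the number $k_0(n)$ of $\pi/4$-separated directions.
}\end{rem}

\begin{rem}{\rm
We have not solved the diameter problem without a curvature assumption, nor
Gromov's problem for the volume. We also do not know whether Theorem
\ref{main1} holds under a lower bound for the Ricci curvature. The sectional
curvature enters our proof in two essential places, the hinge comparison of
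\S4 and the gradient flows of \S5.
}\end{rem}

\end{document}
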